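\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb,amsmath}
\newtheorem{definition}{Definition}[section]
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{prop}[definition]{Proposition}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{cor}[definition]{Corollary}
\newtheorem{ques}[definition]{Question}
\theoremstyle{definition}
\newtheorem{fact}[definition]{Fact}
\newcommand*{\A}{\mathbb{A}}
\newcommand*{\C}{\mathbb{C}}
\newcommand*{\Q}{\mathbb{Q}}
\newcommand*{\Z}{\mathbb{Z}}
\newcommand*{\cD}{\mathcal{D}}
\newcommand*{\cE}{\mathcal{E}}
\newcommand*{\cG}{\mathcal{G}}
\newcommand*{\cJ}{\mathcal{J}}
\newcommand*{\cL}{\mathcal{L}}
\newcommand*{\cM}{\mathcal{M}}
\newcommand*{\cN}{\mathcal{N}}
\newcommand*{\cO}{\mathcal{O}}
\newcommand*{\cX}{\mathcal{X}}
\newcommand*{\cZ}{\mathcal{Z}}
\newcommand*{\sT}{\mathsf{T}}
\newcommand*{\ov}{\overline}
\newcommand*{\wh}{\widehat}
\newcommand*{\sm}{\setminus}
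\newcommand*{\seq}{\subseteq}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Lie}{Lie}

\begin{document}

\title{The first order theory of rings of entire algebroid functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We will prove that the ring of entire algebroid functions satisfies Rumely's local-global principle and is decidable, and that both facts remain true when only square root branch points are allowed.
\end{abstract}

\maketitle

\section{Introduction}\label{S-intro}

In \cite{LPPT} L'Innocente, Point, Puninski and Toffalori determined the Ziegler spectrum of the ring $E$ of entire functions, with decision problems in view. For another B\'ezout domain, the ring of all algebraic integers, such problems are well understood. This ring satisfies the local-global principle of Rumely \cite{Rum}, from which van den Dries \cite{vdD} derived its decidability; axioms were found in \cite{DM} and \cite{PS}, and its modules were treated in \cite{LP}. By contrast, the ring $E$ is undecidable \cite{Rob}, and Hilbert's tenth problem for $E$ (see \cite{LiPh}) is, as far as we know, still open. However, the proper analogue of the ring of algebraic integers is the ring $E_\infty$ of \textbf{entire algebroid functions}, that is, of all roots of monic polynomials over $E$. L'Innocente and Point \cite[Sect. 1]{LP}, referring to van den Dries and Macintyre \cite[5.6]{DM}, record that the local-global principle is not known for this ring.

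In this paper we will prove this principle, and show that it requires very little branching. Let $E_e$ consist of the entire algebroid functions all of whose ramification indices divide $e$. Thus $E_1=E$, and functions in $E_2$ have only square root branch points. Let $V$ be a smooth geometrically irreducible variety of positive dimension, given by equations with entire coefficients, and suppose that these equations have a power series solution at each point of $\C$. We will show that, for every sufficiently large $n$, they have an $n$-valued solution in $E_2$ (Theorem \ref{lgp}). One cannot do without branching. For instance, by Picard's theorem $z$ is not a sum of two units of $E$, but it is the sum of the units $(z\pm\sqrt{z^2-4})/2$ of $E_2$.

Further we will prove that, if $e$ is even or $\infty$, then the whole first order theory of $E_e$, with a constant for $z$, is decidable (Theorem \ref{dec}). In particular Hilbert's tenth problem over these rings has a positive solution. The theory of the ring does not change when $\C$ is replaced by another open Riemann surface. Finally we will obtain a transfer principle between complex analysis and number theory (Theorem \ref{transfer}): a sentence is true in $E_e$ iff, for all sufficiently divisible $N$, it is true in the ring constructed in the same way from $\Z[1/N]$. We do not settle Hilbert's tenth problem for $E$ itself.

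We follow Moret-Bailly \cite{MB} in passing to the generalized Jacobian of a curve. His argument relies on finiteness and compactness properties of global fields, whereas here the residue fields are $\C$ and there may be infinitely many places of bad reduction. We will use instead the exponential sequence of this Jacobian. The branching is then reduced by moving the solution in a pencil with simple ramification; pencils of this kind are familiar in field arithmetic, see \cite{GJ}. The model theory follows the back-and-forth pattern which is usual for local-global principles, see \cite{PS}, \cite{Dar} and \cite{Ers}. Because the quotient field of $E_2$ is not algebraically closed, our axioms will also include a form of Hilbert's irreducibility theorem.

\section{Rings of algebroid functions}\label{S-rings}

We will treat functions and numbers side by side. In the \textbf{analytic case} $\Sigma_F$ is a connected noncompact Riemann surface, $\cO_F$ is its ring of holomorphic functions, and $F$ is its field of meromorphic functions. A subset of $\Sigma_F$ is \textbf{small} if it is closed and discrete. In the \textbf{arithmetic case}, which is needed only for the transfer principle, $F=\Q$, $\cO_F=\Z[1/N]$, the set $\Sigma_F$ consists of the primes not dividing $N$, and small means finite. Elements of $\Sigma_F$ are identified with the corresponding valuations. A \textbf{place} of an algebraic extension of $F$ is an extension of one of these valuations.

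If $L/F$ is finite, then $\cO_L$ will denote the integral closure of $\cO_F$ in $L$, and $\Sigma_L$ the set of places of $L$. A subset of $\Sigma_L$ is small if its image in $\Sigma_F$ is. In the analytic case $\Sigma_L$ is again a connected noncompact Riemann surface, and $\cO_L$, $L$ consist of its holomorphic and meromorphic functions, see \cite[\S 8]{For}. Outside a small set $L/F$ is unramified, and a given nonzero element of $L$ is a unit. For $y\in\Sigma_L$ we write $\cO_y$ for the valuation ring, $L_y$ for the henselization and $\wh L_y$ for the completion of $L$. Recall that $L_y$ is algebraically closed in $\wh L_y$.

The theorems of Weierstrass and Mittag-Leffler \cite[\S 26]{For}, or the Chinese remainder theorem, give the following.

\begin{fact}\label{approx}
Let $S\seq\Sigma_L$ be small and, for $y\in S$, let $U_y\seq\wh L_y^{\,r}$ be nonempty and open. The set of $a\in L^r$ which lie in each $U_y$ and are integral outside $S$ contains a coset $a_0+b\,\cO_L^r$, where $0\neq b\in\cO_L$. In particular it is Zariski dense.
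\end{fact}

We will need Hilbert's irreducibility theorem inside such a coset.

\begin{lemma}\label{hilbert}
Let $a_0\in L$ and $0\neq b\in\cO_L$. Given finitely many finite extensions of $L(T)$, there are infinitely many $t\in a_0+b\,\cO_L$ such that the prime $T-t$ is inert in all of them.
\end{lemma}
\begin{proof}
After a linear change of $T$ we may assume that $a_0=0$ and $b=1$. The arithmetic case is classical, see \cite[Ch. 13]{FJ}, so we consider the analytic one.

Let $M/L(T)$ be a finite extension containing the given ones, and let $L_1$ be the algebraic closure of $L$ in $M$. Then $M$ is generated over $L_1(T)$ by a root of an absolutely irreducible polynomial $q(T,U)=\sum c_{ij}T^iU^j$ over $L_1$ which is monic in $U$. If $q(t,U)$ is irreducible over $L_1$, then a prime of $M$ above $T-t$ has residue degree $[M:L(T)]$. Hence $T-t$ is inert in $M$ and in all intermediate fields.

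By the Bertini--Noether theorem there is a point $y\in\Sigma_{L_1}$, unramified over $L$, at which the $c_{ij}$ are holomorphic and $q_0=\sum c_{ij}(y)T^iU^j$ is irreducible over $\C$. Choose $u\in\cO_L$ with a simple zero at $y$, and put $t=\mu u$ for large $\mu\in\C$. In the local coordinate $\zeta=\mu u$ we have $q(t,U)=\sum c_{ij}(\zeta/\mu)\zeta^iU^j$, and this tends to $q_0(\zeta,U)$ uniformly on bounded sets of $\zeta$. There are finitely many loops in the $\zeta$-plane, avoiding the zeroes of the discriminant, whose monodromy generates a transitive group on the roots of $q_0$. For large $\mu$ the same holds for $q(t,U)$, hence this polynomial is irreducible over $L_1$.
\end{proof}

Now let $e$ be a positive integer or $\infty$, and let $y\in\Sigma_F$. If $e$ is finite, then $\Omega_y$ will denote the compositum of the tamely ramified extensions of $F_y$ whose ramification index divides $e$. If $e=\infty$, then $\Omega_y$ is the algebraic closure of $F_y$. Thus $\Omega_y/F_y$ is Galois, the residue field of $\Omega_y$ is algebraically closed, and its value group is isomorphic to $\Z$ or $\Q$ respectively.

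Let $K_e$ consist of the elements algebraic over $F$ whose minimal polynomial splits in every $\Omega_y$. This is a Galois extension of $F$. Let $R_e$ be the integral closure of $\cO_F$ in $K_e$, that is, the ring of elements which are integral at every place. When $\Sigma_F=\C$ this is the ring $E_e$, and in the arithmetic case we denote it by $\Z_{e,N}$.

From now on \textbf{$e$ is even or $\infty$}, $K=K_e$, and $L$ ranges over finite extensions of $F$ inside $K$. For a place $w$ of $K$ let $K_w$ be the henselization, and let $L_w\seq K_w$ be that of $L$. Since $K/L$ is Galois, the isomorphism type of $K_w$ over $L$ depends only on the restriction of $w$ to $L$.

\begin{lemma}\label{local}
1) If $w$ lies above $y\in\Sigma_F$, then $K_w\cong\Omega_y$.

2) Given $r$ and finitely many places of $L$, each of them has at least $r$ extensions to a suitable finite extension of $L$ inside $K$.

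3) Let $S\seq\Sigma_L$ be small, and let $\theta$ be a formula of valued fields with parameters in $L$. There is a finite extension $L'$ of $L$ inside $K$ such that, for each $w$ above $S$, the set $\theta(K_w)$ is either empty or contains a point with coordinates in $L'_w$.
\end{lemma}
\begin{proof}
1) We have $K_w\seq\Omega_y$ by definition, and may assume that $e$ is finite. In the analytic case $K$ contains $h^{1/e}$, where $h\in\cO_F$ has a simple zero at $y$, and this suffices.

In the arithmetic case let $y=p$, and let $\alpha\in\Omega_p$ be integral of degree $n\geq2$ over $F_p$. Choose a monic $f\in\Z[U]$ of degree $n$ which is $p$-adically close to the minimal polynomial of $\alpha$, is separable modulo each prime $q\leq n$, $q\neq p$, and has squarefree derivative. There are finitely many primes $q>n$, $q\neq p$, modulo which $f'$ has a multiple root. Choose an integer $t$ which is not a critical value of $f$ modulo these primes, and is divisible by $n!$ and by a high power of $p$. Then, modulo each prime $q\neq p$, the polynomial $f-t$ has no triple root, and it is separable if $q=2$. By Hensel's lemma it has factors of degree at most $2$ over the maximal unramified extension of $F_q$, hence splits in $\Omega_q$. By Krasner's lemma it is irreducible over $F_p$, and one of its roots generates $F_p(\alpha)$. Thus $f-t$ splits in $K$, and $\alpha\in K_w$.

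2) Choose $a\in\cO_F$ which is very close to $1$ at the given places and at those of residue characteristic $2$, and has value one at some other place unramified in $L$. Then $\sqrt a\in K\sm L$, and the given places split in $L(\sqrt a)$. Now iterate.

3) In the arithmetic case $S$ is finite, so any sufficiently large Galois extension $L'/L$ will do. In the analytic case choose $h\in\cO_F$ with simple zeroes at all points below $S$. If $e$ is finite, then $L'=L(h^{1/e})$ satisfies $L'_w=K_w$ for all $w$ above $S$. Let $e=\infty$. By model completeness of algebraically closed valued fields, a nonempty $\theta(K_w)$ has a point algebraic over the field generated by $h$ and the parameters. By compactness its degree can be bounded by some $m$ independent of $w$. Hence we can take $L'=L(h^{1/k})$, where $k=(m[L:F])!$.
\end{proof}

\section{Integral divisors on curves}\label{S-div}

Let $X$ be a smooth geometrically irreducible affine curve over $L$. Let $\ov X$ be its smooth completion, of genus $g$, and let $Z=\ov X\sm X$, a reduced divisor of degree $\delta\geq1$. For a suitable $0\neq d\in\cO_L$ the curve $\ov X$ extends to a smooth projective curve $\ov\cX$ over $\cO_L[1/d]$ with geometrically connected fibres, and $Z$ extends to a finite \'etale subscheme $\cZ$. We fix such a \textbf{model} $\cX=\ov\cX\sm\cZ$, and a nonempty small set $S\seq\Sigma_L$ containing the zeroes of $d$.

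For each $y\in S$ we also fix a \textbf{ball} $B_y$ in $X$. It is given by a centre $x_y\in X(L_y)$ and a lower bound for the values of the coordinates of $x-x_y$, hence makes sense over every valued extension of $L_y$. An effective divisor on $X$ is said to be \textbf{split in $B_y$} if over $\wh L_y$ it is a sum of distinct rational points of $B_y$. It is \textbf{integral} at $y\notin S$ if its closure in $\ov\cX_{\cO_y}$ does not meet $\cZ$.

\begin{prop}\label{divisor}
There are effective divisors on $X$ of arbitrarily large degree which are split in $B_y$ for all $y\in S$ and integral at all $y\notin S$. In the analytic case each degree $n\geq2g+\delta$ occurs.
\end{prop}

The arithmetic case is known. Namely, by \cite[Thm. 1.3]{MB}, given nonempty open sets $U_y\seq X(\wh L_y)$ for $y\in S$, there is a closed point of $X$ which is integral outside $S$ and splits over each $\wh L_y$ into rational points of $U_y$. (The incompleteness hypothesis of that theorem holds because nothing is required at archimedean places.) It remains to add several such points, obtained from disjoint open subsets of the balls.

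For the analytic case we recall the generalized Jacobian.

\begin{fact}\label{jac}(see \cite[Sect. 3]{MB} and \cite[8.1, 9.3]{BLR})
The pairs $(\cM,\alpha)$, where $\cM$ is a line bundle of degree $n$ on $\ov\cX$ and $\alpha$ is a trivialization of $\cM$ along $\cZ$, are represented by a smooth quasi-projective scheme $\cJ^n$ over $\cO_L[1/d]$. It is a torsor under $\cJ=\cJ^0$, an extension of an abelian scheme by a torus. A relative effective divisor $D$ disjoint from $\cZ$ has the class $(\cO(D),1)$, and the divisors in a class $(\cM,\alpha)$ correspond bijectively to the sections of $\cM$ which restrict to $\alpha$. For $n\geq2g+\delta$ the map $\Sym^n\cX\to\cJ^n$ is a Zariski locally trivial bundle of affine spaces.
\end{fact}

We also need a special case of the vanishing theorem for constructible sheaves on Stein manifolds. Since $S$ may be infinite, we include a proof.

\begin{lemma}\label{h2}
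Let $Y$ be a connected noncompact Riemann surface and let $S\seq Y$ be closed and discrete. If $\Lambda$ is a sheaf of abelian groups on $Y$ which is locally constant outside $S$, then $H^2(Y,\Lambda)=0$.
\end{lemma}
\begin{proof}
Triangulate $Y$ so that the points of $S$ are vertices. The cohomology of $\Lambda$ is computed by simplicial cochains whose value on a simplex is a section over its interior, see \cite[8.1]{KS}. The map from the group attached to an edge to the group attached to an adjacent triangle is an isomorphism.

The dual graph is infinite, connected and locally finite. Choose a rooted spanning tree in it. From each triangle with infinitely many descendants draw an arrow to one child with the same property, and from every other triangle draw an arrow to its parent. Different arrows cross different edges, and each triangle is reached along arrows from only finitely many others. Given a $2$-cochain $c$, put $b=0$ on the edges which are not crossed. By induction on the number of triangles from which $\tau$ is reached, choose the value of $b$ on the edge crossed by the arrow from $\tau$ so that the coboundary of $b$ agrees with $c$ on $\tau$. Thus $c$ is a coboundary.
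\end{proof}

\begin{proof}[Proof of Proposition \ref{divisor} in the analytic case]
Put $Y=\Sigma_L$. For $y\in S$ let $u$ be a local coordinate at $y$, and let $M_y$ be the quotient field of the ring $\C\{u\}$ of convergent series, so that $L_y\seq M_y\seq\wh L_y$. By the implicit function theorem $B_y$ contains $n$ distinct $L_y$-points; let $p_y\in\cJ^n(L_y)$ be the class of their sum. The map $X^n\to\cJ^n_L$ is smooth at tuples of distinct points. Hence there is a neighbourhood $W_y$ of zero in $\cJ(\wh L_y)$ such that every class in $p_y+W_y$ contains a divisor split in $B_y$. We claim that there is $p\in\cJ^n(L)$ with
$$
p\in p_y+W_y\ \text{ for } y\in S, \qquad p\in\cJ^n(\cO_y)\ \text{ for } y\notin S. \eqno(*)
$$

Over $Y\sm S$ the scheme $\cJ$ defines a holomorphic family of connected commutative Lie groups. Its exponential map is a surjective local biholomorphism, whose kernel is the local system of period lattices $H_1(\cX_y,\Z)$.

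Let $y\in S$. The semiabelian variety $\cJ_{M_y}$ extends to a smooth commutative group scheme $\cN_y$ of finite type over $\C\{u\}$, for instance the identity component of its N\'eron lft-model \cite[10.2, Thm. 2]{BLR}. This extends the above family of Lie groups to a disc around $y$. Choose $k_y\geq1$ such that all points of $\cN_y(\C[[u]])$ congruent to zero modulo $u^{k_y}$ lie in $W_y$. The exponential map of the extended family is biholomorphic near the origin of the fibre over $y$. Therefore it maps $u^{k_y}\Lie\cN_y$ injectively into $W_y\cap\cJ(M_y)$.

Let $\cE$ be the holomorphic vector bundle on $Y$ which equals $\Lie\cJ$ outside $S$ and has the stalks $u^{k_y}\Lie\cN_y$ at $y\in S$. Let $\cG$ be the sheaf whose sections over $U\seq Y$ are the holomorphic sections of $\cJ$ over $U\sm S$ whose germ at each $y\in U\cap S$ lies in $\exp\cE_y$. We obtain an exact sequence of sheaves
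$$
0\longrightarrow\Lambda\longrightarrow\cE\xrightarrow{\ \exp\ }\cG\longrightarrow0,
$$
where $\Lambda$ is locally constant outside $S$. Since $Y$ is Stein, $H^1(Y,\cE)=0$. Then Lemma \ref{h2} yields $H^1(Y,\cG)=0$.

The holomorphic sections of $\cJ^n$ over $U\sm S$ whose germ at each $y\in U\cap S$ lies in $p_y+\exp\cE_y$ form a $\cG$-torsor, which therefore has a global section $p$. Embed $\cJ^n$ into a projective space. The germ of $p$ at each $y\in S$ is an $M_y$-point, so the ratios of the coordinates of $p$ are meromorphic on all of $Y$. Thus $p\in\cJ^n(L)$, and it satisfies $(*)$.

The divisors in the class $p$ form an affine space, which we identify with $\A^r_L$. By $(*)$ and Fact \ref{jac}, for every $y$ the divisors which satisfy our requirement at $y$ form a nonempty open subset of $\wh L_y^{\,r}$. The universal divisor over $\A^r_L$ is disjoint from $Z$, hence extends over some $\cO_L[1/d']$ to a relative divisor disjoint from $\cZ$. So outside a small set the open subset in question contains $\cO_y^r$. It remains to apply Fact \ref{approx}.
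\end{proof}

\section{The local-global principle}\label{S-lgp}

We have as yet no control over the ramification of the divisor. It will be gained by moving the divisor in a pencil. We keep the notation of the previous section, and write $L[X]$ for the coordinate ring of $X$.

\begin{prop}\label{pencil}
Let $G_1,\dots,G_s\in L[X][U]$ be monic and irreducible over $K(X)$. There are a finite extension $L'$ of $L$ inside $K$ and a point $P\in X(L')$ such that the following holds.

1) $P$ lies in $B_y$ at every place above $y\in S$.

2) $P$ is an integral point of $\cX$ at every other place.

3) Each $G_j(P,U)$ is irreducible over $L'$.

In the analytic case we can take $L'=L(P)$ of any degree $n\geq2g+\delta+2$ over $L$.
\end{prop}
\begin{proof}
Choose $D$ as in Proposition \ref{divisor}, of degree $n\geq2g+\delta+2$. It is reduced, because $S$ is nonempty. Let $H=H^0(\ov X,\cO(D-Z))$. For $h\in H$ the function $1+h$ equals $1$ on $Z$, hence $D_h=D+\mathrm{div}(1+h)$ is an effective divisor on $X$ of degree $n$.

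For $y\notin S$ let $\cD$ be the closure of $D$ over $\cO_y$, and let $H_y\seq H$ be the lattice of sections of $\cO(\cD-\cZ)$. Since $H^1$ vanishes, $H_y$ maps onto the corresponding space $\ov H_y$ for the special fibre. If $h\in H_y$, then the section $1+h$ of $\cO(\cD)$ is invertible along $\cZ$. So its zero scheme $\cD_h$ is finite and flat over $\cO_y$, and is contained in $\cX$. By the Riemann--Roch theorem, after passing to algebraic closures, the sections in $H$ and in $\ov H_y$ have arbitrary jets of order two at any given point.

We say that $h\in H$ is \textbf{good at $y$} if either $y\in S$ and $D_h$ is split in $B_y$; or $y\notin S$, $h\in H_y$ and $\cD_h$ is \'etale. This condition is $y$-adically open, and $0$ is good outside a small set $S_1$ disjoint from $S$.

Let $y\in S_1$. The requirement that $1+\bar h$ has a multiple zero at a given point of the special fibre has codimension two in $\ov H_y$. Hence $1+\bar h$ has only simple zeroes for all $\bar h$ in a nonempty Zariski open set. In the analytic case it follows that some $h$ is good at $y$. In the arithmetic case $S_1$ is finite, so by Lemma \ref{local} the same is true after replacing $L$ by a finite extension inside $K$, and $S$, $S_1$ by their preimages.

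Likewise a general $h\in H$ has polar divisor $D$, and there is no geometric point $x$ of $X\sm D$ at which $h-h(x)$ vanishes to order three. By Fact \ref{approx} we can choose such an $h$ which is good at all $y\in S_1$. Then $\varphi=-1/h$ is a function of degree $n$ whose fibre over $c\in\A^1$ is $D_{ch}$, and none of these fibres has a triple point. In other words, the scheme of pairs $(x,c)$ such that the section $1+ch$ vanishes to order three at $x$ is empty over $L$. It is then empty over some $\cO_L[1/d']$. So there is a small set $S_2\supseteq S\cup S_1$ such that, for all $y\notin S_2$ and $c\in\cO_y$, we have $h\in H_y$ and the special fibre of $\cD_{ch}$ has multiplicities at most two. We include in $S_2$ all places ramified over $F$, and all places of residue characteristic $2$.

By Fact \ref{approx} there is a coset of elements $t\in L$ which are integral outside $S_2$, and so close to $1$ on $S_1$ and to $0$ on $S_2\sm S_1$ that $th$ is good at every $y\in S_2$. By Lemma \ref{hilbert} we can choose $t$ in this coset so that $\varphi-t$ is inert in the extensions $L(X)$ and $L(X)[U]/(G_j)$ of $L(\varphi)$, and $D_{th}$ avoids the zeroes of the discriminants of the $G_j$. Then $D_{th}$ is a single closed point $P$, whose residue field $L'$ has degree $n$ over $L$, and 1)--3) hold.

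It remains to check that $L'\seq K$. Because $th$ is good, $L'/L$ is unramified above $S_2$. Let $y\notin S_2$. Over the strict henselization of $\cO_y$ the scheme $\cD_{th}$ is a disjoint union of finite flat schemes of degree at most two. So the places of $L'$ above $y$ are tame over $F$, with ramification index at most two. Since $e$ is even or $\infty$, every $F$-embedding of $L'$ into the algebraic closure of $F_y$, $y\in\Sigma_F$, lands in $\Omega_y$, as desired.
\end{proof}

We restate this without reference to $L$ or to models. The resulting statement will serve as an axiom.

\begin{prop}\label{axiom}
Let $X$ be a smooth geometrically irreducible affine curve over $K$, let $f_1,\dots,f_m$ be units of $K[X]$, and let $G_1,\dots,G_s\in K[X][U]$ be monic and irreducible over $K(X)$. Let $\theta_0,\dots,\theta_r$ be formulae of valued fields, with parameters in $K$, which define subsets of $X$. Suppose that the following holds.

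a) For every place $w$ the set $\theta_0(K_w)$ has nonempty interior in $X(K_w)$, and contains every point at which all $f_j$ have value zero.

b) For each $i\geq1$ there is a place $w$ such that $(\theta_0\wedge\theta_i)(K_w)$ has nonempty interior.

Then there is $P\in X(K)$ which satisfies $\theta_0$ in every $K_w$, satisfies each $\theta_i$ in some $K_w$, and is such that each $G_j(P,U)$ either splits or has no root in $K$.
\end{prop}
\begin{proof}
Choose $L$ over which everything is defined, and a model $\cX$ on which the $f_j$ are units. Include in $S$ the restrictions of the places from b). We enlarge $L$ as in Lemma \ref{local}, parts 3) and 2), replacing $S$ by its preimage. After this the interior of $\theta_0$ has an $L_y$-point for each $y\in S$. Further, there are distinct $y_1,\dots,y_r\in S$ such that the interior of $\theta_0\wedge\theta_i$ has an $L_{y_i}$-point. Take the balls $B_y$ inside these sets, and apply Proposition \ref{pencil}. Outside $S$ all $f_j(P)$ have value zero, so $\theta_0$ holds there too. Finally $K/L'$ is Galois, hence an irreducible polynomial over $L'$ with a root in $K$ splits in $K$.
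\end{proof}

Now we are ready to treat varieties of any dimension. A point of an affine space over a valued field is called integral if its coordinates are.

\begin{theorem}\label{lgp}
Let $e$ be even or $\infty$, and let $V$ be a smooth geometrically irreducible locally closed subvariety of an affine space over $K=K_e$.

1) $V$ has a point with coordinates in $R_e$ iff it has an integral point over $K_w$ for every place $w$. If $e=\infty$, then smoothness is not needed.

2) In the analytic case suppose that $V$ is defined over $F$, has positive dimension, and has a formal power series point at every $y\in\Sigma_F$. Then, for every sufficiently large $n$, it has a point of degree $n$ over $F$ with coordinates in $R_2$.
\end{theorem}
\begin{proof}
1) Necessity is clear. Suppose that the local points exist. We may assume that $V$ has dimension $k\geq1$ and is defined over $L$. Let $Q_1$ be any nonempty finite reduced subscheme of $V$. Outside a small set $S$ its points are integral and unramified over $L$, hence provide integral points over $K_w$. By Lemma \ref{local} we may assume that $V$ has an integral $L_y$-point for each $y\in S$.

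Choose an \'etale map $\pi$ from a dense open subset of $V$ to $\A^k$. For $y\in S$ the integral points of $V(\wh L_y)$ form a nonempty open set. It is Zariski dense by smoothness, and its image under $\pi$ is open. By Fact \ref{approx} some $a\in L^k$ lies in all these images. Then the finite reduced scheme $Q_2=\pi^{-1}(a)$ has an integral $L_y$-point for each $y\in S$.

By Bertini's theorem with base points \cite{KA} there is a smooth geometrically irreducible curve in $V$, defined over $L$, which contains $Q_1\cup Q_2$. At each place its integral points form a nonempty open, hence infinite, set. So they survive when we shrink it to an affine curve $X$ on which each coordinate is zero or a unit. Now apply Proposition \ref{axiom}, where the $f_j$ are the nonzero coordinates and $\theta_0$ says that they are integral.

If $e=\infty$, then $K_w$ is algebraically closed. So the smooth locus of an irreducible variety is dense in it for the valuation topology, and we may pass to this locus.

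2) Take $e=2$. The above construction of $X$ works with $L=F$, and $X$ has an integral $F_y$-point for every $y$. Choose a model on which the nonzero coordinates are units, take the balls around integral points, and apply Proposition \ref{pencil}.
\end{proof}

The valuation rings of the places of $E_\infty$ are among its localizations at maximal ideals. Thus Theorem \ref{lgp} contains Rumely's principle for $E_\infty$, and shows that the free maximal ideals can be omitted from its hypothesis.

\section{Model theory of fields with places}\label{S-model}

If $e$ is finite, let $\sT_{loc}$ be the theory of henselian valued fields of characteristic zero whose residue field is algebraically closed and whose value group is a $\Z$-group. If $e=\infty$, let it be the theory of algebraically closed nontrivially valued fields of characteristic zero. The residue characteristic is not specified. We need the following two forms of quantifier elimination.

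\begin{fact}\label{qe}
Let $\theta(x)$ be a formula of valued fields without parameters, where $x$ is a tuple of variables.

1) There are finitely many $p_j\in\Z[x]$ such that, in each model of $\sT_{loc}$, the truth value of $\theta$ is locally constant on each set on which some prescribed $p_j$, and no others, vanish.

2) One can compute an integer $N>0$, finitely many $p_j\in\Z[x]$, and a Boolean combination of equations $p_j=0$ and of formulae of ordered groups in the values of the nonzero $p_j$, which is equivalent to $\theta$ in all models of $\sT_{loc}$ where $N$ has value zero.
\end{fact}

Here 1) follows from quantifier elimination relative to leading terms, see \cite{Bas} and \cite{Fle}, since leading terms are locally constant away from zero. By compactness and proof search, 2) reduces to the following statement: in residue characteristic zero an isomorphism of valued subfields is elementary as soon as it is elementary on values. The multiplicative groups of the residue fields are divisible, so one can choose angular components compatible with this isomorphism, and the statement follows from Pas' theorem \cite{Pas}.

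By a \textbf{field with places} we will now mean an arbitrary field $K$ with a family of embeddings into models $K_w$ of $\sT_{loc}$. We regard it as a two-sorted structure, with a sort for the places $w$ and, for each $\theta$, a predicate saying that $\theta(x)$ holds in $K_w$. These structures form an elementary class. Its axioms say that the predicates respect Boolean connectives and substitutions of variables, agree with $K$ on polynomial equations, and hold identically when $\theta$ follows from $\sT_{loc}$. By compactness this ensures that the fields $K_w$ exist.

Let $\sT$ be the theory of fields with places which satisfy the following.

A1) Any finitely many nonzero elements have value zero at some common place.

A2) A monic polynomial over $K$ which splits in every $K_w$ splits in $K$.

A3) The statement of Proposition \ref{axiom} holds.

\begin{lemma}\label{models}
The theory $\sT$ is recursively axiomatizable, and $K_e$ with its henselizations is a model of $\sT$, in both the analytic and the arithmetic case.
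\end{lemma}
\begin{proof}
For fixed formulae $\theta_i$ and a fixed size of the remaining data, A3 is a first order statement about coefficients, and it can be written down effectively. For the geometric hypotheses this follows from quantifier elimination in algebraically closed fields. Further, $G_j$ is irreducible over $K(X)$ iff its discriminant is nonzero and some linear projection over $K$ maps the curve $G_j=0$ birationally onto a plane curve whose equation, of bounded degree, is irreducible over $K$.

In $K_e$ the axiom A1 is clear, and A3 has been proved. Let $\alpha$ be a root of a polynomial as in A2, and let $y\in\Sigma_F$. An $F$-embedding of $K_e(\alpha)$ into the algebraic closure of $F_y$ induces a place $w$ of $K_e$ with henselization $\Omega_y$, hence sends $\alpha$ into $\Omega_y$. Thus $\alpha\in K_e$.
\end{proof}

Let $\cL$ be the one-sorted language of rings, expanded by predicates $\langle\theta\rangle(x)$ which say that $\theta(x)$ holds at some place. Note that $R_e$ is defined in $K_e$ by the $\cL$-formula $\neg\langle v(x)<0\rangle$. The following theorem describes complete $\cL$-types.

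\begin{theorem}\label{types}
Let $K,K'$ be models of $\sT$, and let $A\seq K$, $A'\seq K'$ be relatively algebraically closed subfields. Then every isomorphism $A\to A'$ of $\cL$-substructures is elementary for $\cL$.
\end{theorem}
\begin{proof}
We identify $A$ with $A'$, and assume that $K,K'$ are $|A|^+$-saturated. Let $b\in K\sm A$, and let $B$ be the algebraic closure of $A(b)$ in $K$. By back-and-forth it suffices to find an $\cL$-embedding of $B$ into $K'$ over $A$ whose image is relatively algebraically closed. By saturation we only have to satisfy finitely many conditions on the image of a finite tuple $c$ from $B$. These conditions are true of $c$ in $K$, have parameters in $A$, and are of the following kinds.

1) Polynomial equations and inequations.

2) A formula $\theta_0(c)$ holds at every place.

3) Each of $\theta_1(c),\dots,\theta_r(c)$ holds at some place.

4) Certain monic polynomials $G_j(c,U)$, which are irreducible over $B$ and of degree at least two, have no root.

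By A2 each $G_j(c,U)$ fails to split at some place of $K$. We add these statements to 3).

Apply Fact \ref{qe}, 2) to $\theta_0$, treating its parameters as further variables. Let $f_1,\dots,f_m$ be the integer $N$ and those $p_j$ which do not vanish at $c$. Enlarge $c$ so that $A[c]$ is smooth and contains $b$, the inverses of the $f_j(c)$, and the inverses of the elements required to be nonzero in 1). Since $A$ is algebraically closed in $B$, the curve $X=\Spec A[c]$ is geometrically irreducible. Each of its points satisfies 1). Since $K'/A$ is regular, the $G_j$ are irreducible over $K'(X)$.

We check the hypotheses a) and b) of A3 in $K'$. By A1 there is a place of $K$ at which all $f_j(c)$ have value zero, and $\theta_0(c)$ holds there. Let $x$ be a point of $X$, over any model of $\sT_{loc}$ containing $A$, at which all $f_j$ have value zero. The same $p_j$ vanish at $x$ as at $c$, and the others have value zero. As the theory of the value group is complete, $\theta_0(x)$ holds. This gives the second half of a).

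Because $c$ is a generic point of $X$ over $A$, Fact \ref{qe}, 1) shows that $c$ is an interior point of each $A$-definable subset of $X(K_w)$ which contains it. Thus b) and the first half of a) hold in $K$. Having nonempty interior is expressed by a formula of valued fields over $A$. So these are quantifier free $\cL$-statements about $A$, and they hold in $K'$.

Now A3 yields a point $P\in X(K')$ satisfying 1)--3). By the conditions added to 3), no $G_j(P,U)$ splits in $K'$. Hence none of these polynomials has a root in $K'$, which is 4).
\end{proof}

\section{Decidability and transfer}\label{S-dec}

First we compare different rings.

\begin{theorem}\label{transfer}
Let $e$ be even or $\infty$.

1) The rings $R_e$ attached to connected noncompact Riemann surfaces are all elementarily equivalent to $E_e$.

2) For each sentence $\sigma$ of the language of rings one can compute an integer $N_0>0$ such that, for every positive multiple $N$ of $N_0$,
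$$
E_e\models\sigma\quad\text{iff}\quad\Z_{e,N}\models\sigma.
$$
\end{theorem}
\begin{proof}
Let $\sT_0$ be $\sT$ together with the axioms saying that each positive integer has value zero at all places. In a model $K$ of $\sT_0$ every polynomial over $\Q$ splits in each $K_w$ by Hensel's lemma, hence $\ov\Q\seq K$ by A2. There is at least one place, and all places are trivial on $\ov\Q$. By Fact \ref{qe}, 2) the $\cL$-structure on $\ov\Q$ is therefore determined by its field structure. Theorem \ref{types} shows that $\sT_0$ decides every $\cL$-sentence. In the analytic case $K_e$ is a model of $\sT_0$, and 1) follows.

Relativize $\sigma$ to the ring of integral elements, and search for a proof of it or of its negation from $\sT_0$. Let $N_0$ be the product of the integers mentioned in the additional axioms used in this proof. If $N_0$ divides $N$, then all axioms used hold in the quotient field of $\Z_{e,N}$.
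\end{proof}

Entire functions cannot be replaced here by complex polynomials. Indeed, $E_e$ is a directed union of rings of holomorphic functions on open Riemann surfaces, hence is a B\'ezout domain. On the other hand, taking norms shows that the ideal of a nontorsion point on the curve $y^2=z^3-z$ does not become principal in any finite extension.

Now we turn to the decision problem, allowing the variable $z$ as a parameter.

\begin{theorem}\label{dec}
If $e$ is even or $\infty$, then the first order theory of the ring $E_e$ with a constant for $z$ is decidable. In particular there is an algorithm which decides whether a system of polynomial equations over $\Z[z]$ has a solution in $E_e$.
\end{theorem}
\begin{proof}
Here $\Sigma_F=\C$. Put $F_0=\ov\Q(z)$, and let $A$ be the algebraic closure of $F_0$ in $K$. We will show that $A$ is a recursive subfield of the computable field $\ov{F_0}$, and that its $\cL$-diagram is recursive.

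Given a formula $\psi$ of valued fields with parameters in $F_0$, we can decide whether it holds in $\Omega_y$ for some $y\in\C$. Indeed, by Fact \ref{qe}, 2) its truth is a decidable condition on the orders at $y$ of finitely many rational functions. Only finitely many tuples of orders occur, and they can be listed.

A single valued algebraic function is rational, so $F_0$ is algebraically closed in $F$. Hence the minimal polynomial $m_a$ of $a\in\ov{F_0}$ over $F_0$ remains irreducible over $F$. Thus $a\in A$ iff there is no $y$ such that $m_a$ fails to split in $\Omega_y$, and this is decidable. A finite tuple from $A$ has the form $q(a)$, where $a\in A$ and $q$ is a tuple of polynomials over $F_0$. Every $F$-embedding of $F(a)$ into $\Omega_y$ extends to $K$. Therefore $\langle\theta\rangle(q(a))$ holds iff some $\Omega_y$ satisfies
$$
\exists\,x\,\big(m_a(x)=0\wedge\theta(q(x))\big),
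$$
which is again decidable.

Add to $\sT$ the $\cL$-diagram of $A$ and, for each monic polynomial over $A$ with no root in $A$, the sentence saying that it has no root. The resulting theory is recursively axiomatizable and holds in $K$. By Theorem \ref{types} it decides all $\cL$-sentences with parameters in $A$. So the set of such sentences true in $K$ is recursive, and it remains to recall that $E_e$ is $\cL$-definable.
\end{proof}

The usual proof that $E$ is undecidable thus breaks down as soon as square root branch points are admitted.

\begin{cor}\label{undef}
If $e$ is even or $\infty$, then none of the subrings $\Z$, $\C$, $E$ is definable in $E_e$, even with parameters.
\end{cor}
\begin{proof}
By Picard's theorem $f\in E$ is constant iff $f\in\{0,1\}$ or $f(1-f)$ is a unit. A constant $c$ is an integer iff $z-c$ divides $\sin\pi z$. So in each case $\Z$ would be definable with parameters. Since Robinson's arithmetic is finitely axiomatized and essentially undecidable, this contradicts Theorem \ref{dec}.
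\end{proof}

For $e=1$ both the local-global principle and decidability fail. Our proof needs $e$ to be even because a general pencil has double points. This leaves the following question.

\begin{ques}
Let $e\geq3$ be odd. Does $E_e$ satisfy the local-global principle, and is its theory decidable?
\end{ques}

\end{document}
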